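\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\usepackage[a4paper,width=16.5cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Ec}{\mathscr{E}}
\newcommand{\Cc}{\mathscr{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{{\rm d}}
\newcommand{\m}{{\rm m}}
\newcommand{\dbar}{\overline\partial}
\newcommand{\nbar}{\overline\nabla}
\newcommand{\Var}{{\rm Var}}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}

\title[Energy of the Coulomb gas on the sphere]{Smoothness of the free energy and central limit theorem for the energy of the Coulomb gas on the sphere}
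\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Green energy of the Coulomb gas of $N$ particles on the Riemann sphere, at any inverse temperature $0<\beta\leq 2$. The gas is determinantal only for $\beta=2$. We prove that every cumulant of order at least two of the energy, divided by $N$, has a finite limit. The free energy is $\Cc^\infty$ and strictly convex on $(0,2]$, and local correlations are $\Cc^\infty$ in $\beta$, so there is no phase transition of any finite order in this range. The energy satisfies a central limit theorem, and the specific heat per particle lies in $(0,1]$. The proof combines a weighted $\dbar$-estimate with a multiscale graph expansion of the cumulants.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The two-dimensional Coulomb gas is a system of equal charges which repel each other logarithmically in a neutralizing background. At inverse temperature $\beta=2$ it is a determinantal point process. Numerical work suggests that it remains a fluid up to $\beta\approx140$; see the lectures \cite{ser}. In thermodynamics, a phase transition is a singularity of the free energy as a function of $\beta$. The derivatives of the free energy are the cumulants of the energy. Thus the absence of phase transitions is a question about the fluctuations of the energy.

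For all $\beta>0$, Lebl\'e-Serfaty \cite{ls1} obtained the order $N$ term of the free energy of the planar gas. The central limit theorem for smooth linear statistics is due to Lebl\'e-Serfaty \cite{ls2} and Bauerschmidt-Bourgade-Nikula-Yau \cite{bbny}. These results do not give the order of the variance of the energy. At $\beta=2$, Jancovici \cite{jan} found the specific heat $\log2-\pi^2/24$. Wu \cite{wu} recently proved a central limit theorem, with this variance per particle, for the Green energy of Bergman determinantal processes on compact Riemann surfaces. He bounds the $r$-th cumulant by $O(N\log^rN)$, using the determinantal formulas throughout. In this paper we treat the whole interval $0<\beta\leq2$, and obtain the asymptotics of all the cumulants.

\medskip

Let $X$ be the Riemann sphere, realized in $\R^3$ as a round sphere of diameter $1$, and let $\omega$ be its area form normalized to have mass $1$. In the stereographic coordinate, the chordal distance is
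$$d(z,z')=\frac{|z-z'|}{\sqrt{(1+|z|^2)(1+|z'|^2)}}.$$
The \textit{Green function} of $(X,\omega)$ is $G=\log d+1/2$. It has mean zero in each variable. The \textit{Green energy} and the \textit{Coulomb gas} are
$$\Ec_N:=\sum_{j\neq k}G(x_j,x_k),\qquad \bP_N:=\frac1{Z_N(\beta)}\,e^{\frac\beta2\Ec_N}\,\omega(x_1)\cdots\omega(x_N).$$
The density of $\bP_N$ is proportional to $\prod_{j<k}d(x_j,x_k)^\beta$. For $\beta=2$, this is the Bergman determinantal process of $\mathcal O(N-1)$. Define the \textit{free energy}
$$f_N(\beta):=\frac1N\log Z_N(\beta)-\frac\beta4\log N.$$
Our main result is the following. At $\beta=2$, derivatives of the limit are taken from the left.

\begin{theorem}\label{thm-main}
There is a function $f\in\Cc^\infty((0,2])$ such that $f_N$ converges to $f$, with all its derivatives, uniformly on compact subsets of $(0,2]$. It satisfies
$$0<\beta^2f''(\beta)\leq1.$$
For every $0<\beta\leq2$, as $N\to\infty$,
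$$\frac{\Ec_N-\E(\Ec_N)}{\sqrt{\Var(\Ec_N)}}\longrightarrow\mathcal N(0,1)\quad\text{in law},$$
with
$$\E(\Ec_N)=\frac12N\log N+2f'(\beta)N+o(N),\qquad \Var(\Ec_N)=4f''(\beta)N+o(N).$$
More generally, the $r$-th cumulant of $\Ec_N$ is $2^rf^{(r)}(\beta)N+o(N)$ for every $r\geq2$.
\end{theorem}

The number $\beta^2f''(\beta)$ is the specific heat per particle. By \cite{wu}, it equals $\log2-\pi^2/24$ at $\beta=2$.

The same regularity holds for local correlations. For a real Lipschitz function $h$ with compact support in $\C^m$, define the \textit{local statistic}
\begin{equation}\label{defS}
S_N(h):=\sum_{j_1,\dots,j_m\ \rm distinct}h\big(\sqrt Nz_{j_1},\dots,\sqrt Nz_{j_m}\big),
\end{equation}
where $z_j$ is the stereographic coordinate of $x_j$.

\begin{theorem}\label{thm-local}
The functions $\beta\mapsto\E(S_N(h))$ converge, with all their derivatives, uniformly on compact subsets of $(0,2]$. In particular, their limit is $\Cc^\infty$.
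\end{theorem}

The closest earlier work for $\beta\neq2$ is that of Boursier-Lebl\'e \cite{bl}. For $\beta\leq2$, they prove that the planar gas has exponentially decaying correlations, a unique Gibbs state among processes with controlled fluctuations, and an infinite-volume limit. The clustering estimate (Lemma \ref{lem-cluster}) and the existence of the local limit (Proposition \ref{prop-limit}) are spherical counterparts of their results, and we claim no novelty for these two facts. We prove them because we need them in a precise form. To our knowledge, the smoothness in $\beta$ to all orders on $(0,2]$, and the central limit theorem for the energy at every $\beta<2$, are new.

Clustering does not directly bound the cumulants of $\Ec_N$, because the interaction is not integrable at infinity. We split the Green function into dyadic scales and expand the cumulants in graphs. Since the total charge is fixed, one derivative is gained at each end of an edge. This turns the logarithm into a kernel of size $|x-y|^{-2}$, which still just fails to be integrable. The remaining gain comes from rotation invariance: every graph with a bridge vanishes. For the other graphs, a power counting argument gives the factor $\ell^{-2}$, where $\ell$ is the largest scale. The sum over scales then converges, with no logarithmic loss.

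Several tools are borrowed. The $\dbar$-estimate of H\"ormander \cite{hor} was used for fluctuations of Bergman processes by Berman \cite{ber}. Writing a covariance through a Laplacian on $1$-forms is the method of Helffer-Sj\"ostrand \cite{hs}, and the exponential weights follow Combes-Thomas \cite{ct} and Delin \cite{del}. The sub-mean value argument for close pairs is in the spirit of Thoma \cite{tho}. The use of neutrality goes back to the sum rules surveyed in \cite{mar}, and power counting to Weinberg \cite{wei}.

We do not prove that $f$ is real analytic, nor do we prove that it agrees with the planar free energy of \cite{ls1}. The restriction $\beta\leq2$ is essential in Section \ref{sec-dbar}, and our argument uses the symmetry of the sphere. In higher dimension we obtain only a variance bound, see Section \ref{sec-remk}.

\medskip
\noindent\textbf{Some notation.} Throughout, $b:=\beta/2\in(0,1]$ and $N$ is large. The symbol $\lesssim$ denotes an inequality up to a constant. All constants, including those written $c,C>0$, are independent of $N$ and uniform for $\beta$ in a compact subset of $(0,2]$. They may depend on the order of the moment or cumulant considered, and on fixed test functions. We write $\|\cdot\|_p$ for the norm of $L^p(\bP_N)$, and $\nabla_j$ for the gradient in $x_j$. Joint cumulants are denoted by $\kappa(Y_1,\dots,Y_r)$, and $\kappa_r(Y):=\kappa(Y,\dots,Y)$.

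\section{Auxiliary estimates for the $\dbar$-operator}\label{sec-dbar}

In this section, $\nabla$ and $\Delta$ refer to the round metric $|\dd z|/(1+|z|^2)$ and to its product on $X^N$. Put
$$\sigma_{jk}:=\log d(x_j,x_k)^2,\qquad H:=\sum_{j<k}\sigma_{jk}=\Ec_N-\frac{N(N-1)}2.$$
Outside the diagonal, $\Delta_j\sigma_{jk}=-4$ and $|\nabla_j\sigma_{jk}|\leq2/d(x_j,x_k)$.

For a smooth real function $\varphi$ on $X$, let $\bP_N^\varphi$ be the probability measure with density proportional to $e^{bH-\sum\varphi(x_j)}$. Define
$$s_N:=b(N-1)+2\geq bN,\qquad \theta:=s_N+\frac14\Delta\varphi.$$

\begin{proposition}\label{prop-cov}
Assume $\theta>0$ on $X$. Let $w>0$ be a Lipschitz function on $X$ with $|\nabla w|^2\leq\theta w^2$. For real symmetric Lipschitz functions $F,F'$ on $X^N$, we have
\begin{equation}\label{cov}
\Cov^\varphi(F,F')^2\leq\frac14\,\E^\varphi\Big(\sum_j\frac{w(x_j)^2|\nabla_jF|^2}{\theta(x_j)}\Big)\,\E^\varphi\Big(\sum_j\frac{|\nabla_jF'|^2}{w(x_j)^2\theta(x_j)}\Big)
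\end{equation}
and
\begin{equation}\label{poincare}
\Var^\varphi(F)\leq\frac14\,\E^\varphi\Big(\sum_j\frac{|\nabla_jF|^2}{\theta(x_j)}\Big).
\end{equation}
\end{proposition}

\begin{proof}
By approximation, we may assume that $F,F'$ are smooth. Fix a smooth convex nondecreasing function $\chi$ with $\chi(s)=s$ for $s\geq-1$ and $\chi$ constant for $s\leq-3$. Put $\chi_T(s):=T\chi(s/T)$. Then
$$\chi_T(s)\geq s,\qquad 0\leq\chi_T'\leq1,\qquad 0\leq\chi_T''\leq C/T.$$
Endow $M:=\mathcal O(N-1)^{\boxtimes N}$ with the Fubini-Study metric multiplied by
$$\exp\Big(-(1-b)\sum_{j<k}\chi_T(\sigma_{jk})-\sum_j\varphi(x_j)\Big).$$
This metric is smooth and invariant under permutations. The Vandermonde determinant $D=\prod_{j<k}(z_j-z_k)$ is a holomorphic section of $M$. As $T\to\infty$, its squared norm increases to $e^{bH-\sum\varphi(x_j)}$. So it is enough to prove the inequalities for the probability measure proportional to $|D|^2\omega^{\otimes N}$, for fixed $N$ and all large $T$. We normalize the $L^2$ product so that $\|D\|=1$.

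Norms of forms are normalized by $|\dbar F|^2=|\nabla F|^2/4$ for real $F$. Then the curvature of $\mathcal O(1)$ is the identity, and the Ricci curvature of $X$ is twice the identity. For $M$-valued $(0,1)$-forms, the Bochner-Kodaira formula (see \cite[Section 1.4]{mm}) reads
\begin{equation}\label{bochner}
\lp\Box\alpha,\alpha'\rp=\lp\nbar\alpha,\nbar\alpha'\rp+\lp R\alpha,\alpha'\rp.
\end{equation}
Here $\Box=\dbar\dbar^*+\dbar^*\dbar$, $\nbar$ is the $(0,1)$-part of the Chern connection, and $R$ is the curvature of $M\otimes K_{X^N}^{-1}$. Write $\alpha=\sum\alpha_j$ according to the factors of $X^N$. A direct computation gives, pointwise,
\begin{align}
(R\alpha,\alpha')=\sum_j\Big(\theta(x_j)&+(1-b)\sum_{k\neq j}\big(1-\chi_T'(\sigma_{jk})\big)\Big)(\alpha_j,\alpha_j')\nonumber\\
&+(1-b)\sum_{j<k}\chi_T''(\sigma_{jk})\,\big(v_{jk}\alpha,v_{jk}\alpha'\big),\label{curv}
\end{align}
where $v_{jk}\alpha$ is the contraction of $\alpha$ with $\partial\sigma_{jk}$. It is the sum of a term in $\alpha_j$ and a term in $\alpha_k$, with coefficients of modulus at most $1/d(x_j,x_k)$. Since $b\leq1$, we have $(R\alpha,\alpha)\geq\sum\theta(x_j)|\alpha_j|^2$. In particular, $\Box$ is invertible on $(0,1)$-forms.

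Subtract the mean from $F$. The section $FD$ is antisymmetric and orthogonal to $D$. Every antisymmetric holomorphic section of $M$ is a multiple of $D$, for reasons of degree. Hence $FD$ is orthogonal to all holomorphic sections, and Hodge theory gives
$$FD=\dbar^*\alpha,\qquad\text{where}\quad\Box\alpha=\gamma:=D\,\dbar F.$$
Therefore
\begin{equation}\label{hs}
\Cov(F,F')=\lp\alpha,D\,\dbar F'\rp.
\end{equation}
Let $W$ and $\Theta$ multiply the $j$-th component of a form by $w_j:=w(x_j)$ and $\theta(x_j)$ respectively. Taking $\alpha'=\alpha$ in \eqref{bochner} gives $\|\Theta^{1/2}\alpha\|\leq\|\Theta^{-1/2}\gamma\|$. With \eqref{hs}, this proves \eqref{poincare}.

Now take $\alpha'=W^2\alpha$. Completing the square, we have pointwise
$$\Re\big(\nbar\alpha_j,\nbar(w_j^2\alpha_j)\big)\geq-|\dbar w(x_j)|^2|\alpha_j|^2\geq-\frac14\theta(x_j)w_j^2|\alpha_j|^2.$$
For complex numbers $p,q$,
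$$\Re\big((p+q)\overline{(w_j^2p+w_k^2q)}\big)=|w_jp+w_kq|^2+(w_j-w_k)^2\Re(p\overline q).$$
So the last sum in \eqref{curv} has real part at least
$$-\frac CT\sum_{j<k}\frac{(w_j-w_k)^2}{d(x_j,x_k)^2}\,|\alpha_j|\,|\alpha_k|.$$
As $w$ is positive and Lipschitz and $N$ is fixed, this is at least $-\frac14|\Theta^{1/2}W\alpha|^2$ for large $T$. We deduce that
$$\frac12\|\Theta^{1/2}W\alpha\|^2\leq\Re\lp\gamma,W^2\alpha\rp\leq\|\Theta^{-1/2}W\gamma\|\,\|\Theta^{1/2}W\alpha\|.$$
Inserting this bound in \eqref{hs} and using the Cauchy-Schwarz inequality gives \eqref{cov}.
\end{proof}

The next lemma will give the lower bound for the variance.

\begin{lemma}\label{lem-generator}
For every smooth real function $F$ on $X^N$, under $\bP_N$,
$$\E\big((\Delta F+b\nabla H\cdot\nabla F)^2\big)\lesssim\E\big(|\nabla^2F|^2\big)+N\,\E\big(|\nabla F|^2\big).$$
\end{lemma}

\begin{proof}
Apply \eqref{bochner}, with $\varphi=0$, to $\alpha=\alpha'=D\,\dbar F$. Since $\dbar\alpha=0$, the left hand side is $\|\dbar^*\alpha\|^2$. Outside the diagonals,
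$$\Re\big(\dbar^*\alpha/D\big)=-\frac14\big(\Delta F+\nabla\log|D|^2\cdot\nabla F\big),$$
and $\nabla\log|D|^2\to b\nabla H$ as $T\to\infty$. On the right hand side, $|\nbar\alpha|\lesssim|D|\,|\nabla^2F|$, and the coefficients in the first sum of \eqref{curv} are at most $N+1$. The integral of the second sum tends to zero, because $\chi_T''\leq C/T$ and $d(x_j,x_k)^{2b-2}$ is integrable. We conclude by Fatou's lemma.
\end{proof}

\section{Preliminaries on local observables}\label{sec-pre}

We now rescale the sphere to have diameter $\sqrt N$. Thus $|x-y|=\sqrt N\,d(x,y)$ is the Euclidean distance in $\R^3$. Unless stated otherwise, balls $\B(a,r)\subset X$, gradients and Lipschitz constants refer to the rescaled sphere. Put
$$\m:=N\omega,\qquad\nu:=\sum_j\delta_{x_j}-\m.$$
Then $\m(\B(a,r))=\min(r^2,N)$ and $\nu(1)=0$. By rotation invariance, $\E(\nu)=0$. For $\varphi=0$, Proposition \ref{prop-cov} becomes
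\begin{equation}\label{cov2}
\Cov(F,F')^2\lesssim\E\Big(\sum_jw(x_j)^2|\nabla_jF|^2\Big)\,\E\Big(\sum_jw(x_j)^{-2}|\nabla_jF'|^2\Big)\quad\text{if }\,|\nabla w|\leq\sqrt b\,w.
\end{equation}
Let $n(a,r)$ be the number of particles in $\B(a,r)$.

\begin{lemma}\label{lem-moment}
For every $p\geq2$ and $r\geq1$, we have $\|n(a,r)\|_p\lesssim r^2$. For fixed $r$ and $0<\eta\leq1$, the probability that some particle in $\B(a,r)$ is within distance $\eta$ of another particle is $O(\eta^2)$.
\end{lemma}

\begin{proof}
Let $F$ be symmetric and Lipschitz, with median $F_0$. Applying \eqref{poincare} to the function $|F-F_0|^{p/2}\,{\rm sgn}(F-F_0)$, which has median zero, and using H\"older's inequality, we get $\|F-\E(F)\|_p\lesssim\|\nabla F\|_p$. Take $F=\sum u(x_j)^2$, where $0\leq u\leq1$ is $1$-Lipschitz, equals $1$ on $\B(a,r)$ and vanishes outside $\B(a,r+1)$. Then $|\nabla F|^2\leq4F$, so $\|F\|_p\lesssim r^2+\|F\|_p^{1/2}$. This gives the first assertion.

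Let $\varrho$ be the conditional density of $x_1$ given the other particles, with respect to $\m$. We have $\Delta\log\varrho\geq-4$ in the sense of distributions. The sub-mean value inequality in a conformal chart gives $\varrho(x)\lesssim\int_{\B(x,1)}\varrho\,\dd\m$. Hence the conditional probability that $x_1\in\B(a,r)$ is within distance $\eta$ of another particle is
$$\lesssim\eta^2\cdot\#\{k\neq1:\,x_k\in\B(a,r+1)\}\cdot\int_{\B(a,r+1)}\varrho\,\dd\m.$$
Taking expectations and summing over the particles gives $O\big(\eta^2\,\E(n(a,r+1)^2)\big)$.
\end{proof}

Next we decompose the energy. Fix a smooth function $\lambda$ on $[0,\infty)$, constant on $[0,1/2]$ and equal to $\log t$ for $t\geq1$. Put
$$g(t):=\log t-\lambda(t),\qquad\Phi(t):=\lambda(t)-\lambda(t/2)-\log2.$$
Then $g$ vanishes for $t\geq1$, while $\Phi$ is smooth, constant near $0$ and vanishes for $t\geq2$. Let $L$ be the smallest power of $2$ with $L\geq2\sqrt N$. A \textit{scale} is one of the numbers $\ell=1,2,4,\dots,L/2$. Define
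$$U:=\sum_{j\neq k}g(|x_j-x_k|),\qquad Q_\ell:=\iint\Phi\big(|x-y|/\ell\big)\,\dd\nu(x)\dd\nu(y).$$

\begin{lemma}\label{lem-decomp}
There is a constant $c_0\in\R$, depending only on $\lambda$, such that
$$\Ec_N=\frac12N\log N+c_0N+U+\sum_\ell Q_\ell.$$
\end{lemma}

\begin{proof}
With $t=|x-y|$, put $K(x,y):=G(x,y)-g(t)=\lambda(t)-\frac12\log N+\frac12$. For $t\leq\sqrt N$, the sum $\sum_\ell\Phi(t/\ell)$ telescopes to $\lambda(t)-\lambda(0)-\log L$. As $\nu(1)=0$, we get $\iint K\,\dd\nu\dd\nu=\sum Q_\ell$. Moreover, $\int K(x,\cdot)\,\dd\m=-c_1$ for all $x$, where $c_1:=\int_0^12tg(t)\,\dd t$. Therefore
$$\sum_{j\neq k}K(x_j,x_k)=\sum_\ell Q_\ell-c_1N-N\Big(\lambda(0)-\frac12\log N+\frac12\Big).\qedhere$$
\end{proof}

For each scale $\ell$, fix a maximal $\ell$-separated set $A_\ell\subset X$. It has $O(N/\ell^2)$ points. Fix also a partition of unity $(u_{\ell,a})_{a\in A_\ell}$, with $u_{\ell,a}$ supported in $\B(a,2\ell)$ and $O(1/\ell)$-Lipschitz. We abbreviate $u_{1,a}$ as $u_a$.

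An \textit{$\ell$-bump at $a$} is a complex function $\psi$ supported in $\B(a,5\ell)$, with $|\psi|\leq1$ and Lipschitz constant at most $1/\ell$. By \eqref{poincare}, it satisfies $\|\nu(\psi)\|_2\lesssim1$.

\begin{lemma}\label{lem-factor}
Let $K$ be a smooth function on $\R^3$ supported in the closed ball of radius $2$. There are a finite complex measure $\mu_K$ on $\R^3$, independent of $N$ and $\ell$, and $\ell$-bumps $\psi_{a,\xi},\psi'_{a,\xi}$ at $a$, such that for $x,y\in X$,
$$K\Big(\frac{x-y}\ell\Big)=\sum_{a\in A_\ell}\int\psi_{a,\xi}(x)\,\psi'_{a,\xi}(y)\,\dd\mu_K(\xi).$$
In particular, $\E\big|\iint K((x-y)/\ell)\,\dd\nu\dd\nu\big|\lesssim N/\ell^2$ and $\E|Q_\ell|\lesssim N/\ell^2$.
\end{lemma}

\begin{proof}
Let $u'_{\ell,a}$ be a $1/\ell$-Lipschitz cutoff equal to $1$ on $\B(a,4\ell)$ and supported in $\B(a,5\ell)$. By Fourier inversion, with a Schwartz function $\widehat K$, the left hand side equals
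$$\sum_a\int u_{\ell,a}(x)e^{i\xi\cdot x/\ell}\;u'_{\ell,a}(y)e^{-i\xi\cdot y/\ell}\;\widehat K(\xi)\,\dd\xi.$$
Both factors become $\ell$-bumps after division by $C(1+|\xi|)$.
\end{proof}

Let $o$ be the point $z=0$. A \textit{local observable at $a$} is one of the following:
\begin{itemize}
\item $\nu(\psi)$, where $\psi$ is a $1$-bump at $a$;
\item $U_a:=\sum_{j\neq k}u_a(x_j)g(|x_j-x_k|)$, where $a\in A_1$;
\item the statistic $S:=S_N(h)$ of \eqref{defS}, for a fixed $h$, where $a=o$.
\end{itemize}
Note that $U=\sum_aU_a$. By Lemma \ref{lem-moment}, local observables have bounded moments of all orders. Let $U_a^\eta$ be defined like $U_a$, with $g(t)$ replaced by $g(\max(t,\eta))$. The same lemma and H\"older's inequality give
\begin{equation}\label{trunc}
\|U_a-U_a^\eta\|_p\lesssim\eta^{1/p},\qquad\|\nabla U_a^\eta\|_p\lesssim\eta^{-1}.
\end{equation}

\begin{lemma}\label{lem-cluster}
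If $F_1,\dots,F_p$ are local observables at $a_1,\dots,a_p$, then
$$|\kappa(F_1,\dots,F_p)|\lesssim\exp\big(-c\max_{i,i'}|a_i-a_{i'}|\big).$$
\end{lemma}

\begin{proof}
Let $p\geq2$. Split $\{1,\dots,p\}$ into two non-empty sets $I,J$ such that the corresponding sets of points are at distance $r\geq\max|a_i-a_{i'}|/p$. The cumulant is a polynomial in the mixed moments, which vanishes when these moments factorize between $I$ and $J$. All the moments are bounded. So it is enough to show that
$$\Big|\Cov\Big(\prod_{i\in I'}F_i,\prod_{i\in J'}F_i\Big)\Big|\lesssim e^{-cr}\qquad\text{for }\,I'\subset I,\ J'\subset J.$$
Replace each $U_a$ by $U_a^\eta$. By \eqref{trunc}, this changes the covariance by $O(\eta^c)$. The two products are now Lipschitz, and their gradients have $L^2$ norm $O(1/\eta)$. The component $\nabla_j$ of the first gradient vanishes unless $x_j$ is within bounded distance of $\{a_i:i\in I\}$, and similarly for the second. Apply \eqref{cov2} with $w=\exp\big(\sqrt b\,\dist(\cdot,\{a_i:i\in I\})\big)$. The covariance is $O(\eta^{-2}e^{-\sqrt b\,r})$. Choose $\eta=e^{-\sqrt b\,r/4}$.
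\end{proof}

\section{Expectation and Variance}\label{sec-exp-var}

We first show that local statistics converge. To compare $N+1$ particles with $N$ particles, we create a deep well at the antipode of $o$, which traps exactly one particle. The well increases the curvature $\theta$, so Proposition \ref{prop-cov} applies all along.

\begin{proposition}\label{prop-limit}
For every $0<\beta\leq2$ and every $h$ as in \eqref{defS}, the sequence $\E(S_N(h))$ converges.
\end{proposition}

\begin{proof}
Define $F_N$ like $S_N(h)$, with $\sqrt{s_N}$ in place of $\sqrt N$. We have $s_N/N\to b$. By Lemma \ref{lem-moment}, the expectation of a local statistic is continuous, uniformly in $N$, under uniform convergence of test functions with a common compact support. As $h$ is arbitrary, it is enough to prove that
\begin{equation}\label{cauchy}
\E_{N+1}(F_{N+1})-\E_N(F_N)=O(N^{-2}),
\end{equation}
where the index of $\E$ is the number of particles. Put $F:=F_{N+1}$, regarded as a function of any number of particles. In Steps 1 and 2, we use the sphere of diameter $1$.

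\medskip
\noindent\textbf{Step 1: creating the well.} Let $\rho=(1+|z|^2)^{-1/2}$ be the chordal distance to the antipode of $o$. Fix a smooth cutoff $0\leq\tau\leq1$, equal to $1$ on $\{\rho\leq1/4\}$ and to $0$ on $\{\rho\geq1/2\}$. For $0\leq a\leq3/2$ and $0<\eta\leq1$, put
$$\varphi_{a,\eta}:=a\tau\log(\rho^2+\eta^2).$$
A direct computation gives $\Delta\log(\rho^2+\eta^2)\geq4\eta^2(\rho^2+\eta^2)^{-2}-4$. Let $\phi$ be a fixed smooth function. For $N$ or $N+1$ particles in the potential $\phi+\varphi_{a,\eta}$, we thus have
$$\theta\geq\frac{bN}2+\frac{a\tau\eta^2}{(\rho^2+\eta^2)^2}.$$
First increase $a$ from $0$ to a value in $[1/2,3/2]$, with $\eta=1$. Then decrease $\log\eta$ from $0$ to $-N^3$. Along this path, the derivative $\dot\varphi$ of the potential is supported in $\{\rho\leq1/2\}$, and $|\nabla\dot\varphi|^2\lesssim\theta$. Indeed, on the second part of the path, $|\dot\varphi|=2a\tau\eta^2/(\rho^2+\eta^2)$.

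The derivative of the expectation of $F$ is $-\Cov\big(F,\sum\dot\varphi(x_j)\big)$. Apply \eqref{cov} with
$$w=\exp\Big(\sqrt{bN/2}\,\min\big(d(\cdot,o),1/2\big)\Big).$$
This weight is bounded where $\nabla_jF\neq0$, and it is at least $e^{c\sqrt N}$ on the support of $\dot\varphi$. Also $|\nabla F|\lesssim N^C$. So the derivative is $O(N^Ce^{-c\sqrt N})$. From now on, $\eta:=e^{-N^3}$. For $N$ or $N+1$ particles and $1/2\leq a\leq3/2$, we have shown that
\begin{equation}\label{well}
\E^{\phi+\varphi_{a,\eta}}(F)=\E^\phi(F)+O(N^{-2}).
\end{equation}

\medskip
\noindent\textbf{Step 2: removing the trapped particle.} Put
$$a:=1+b/2,\qquad a':=1-b/2,\qquad\varphi_1:=-b(1-\tau)\log\rho^2.$$
The function $\varphi_1$ is smooth. The weight
$$v:=\rho^{2b}e^{-a\tau\log\rho^2}=e^{-\varphi_1-a'\tau\log\rho^2}$$
is comparable to $\rho^{b-2}$, so $\int_{\rho\leq r}v\,\omega\lesssim r^b$. Define
$$J(F):=\int_{X^N}F\,e^{bH}\prod_{j=1}^Nv(x_j)\,\omega(x_j).$$
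Jensen's inequality gives $J(1)\geq e^{-CN^2}$.

Consider $N+1$ particles $x_0,\dots,x_N$ in the potential $\varphi_{a,\eta}$. By symmetry, we may restrict to the region where $\rho(x_0)\leq\rho(x_j)$ for all $j$. Let $u:=e^{-\varphi_{a,\eta}}$. The mass $I:=\int u\,\omega$ is comparable to $\eta^{-b}$, and the set $\{\rho>\eta^{1/2}\}$ carries a fraction $O(\eta^{b/2})$ of it. In our region $d(x_0,x_j)\leq2\rho(x_j)$, so
$$d(x_0,x_j)^{2b}u(x_j)\lesssim v(x_j).$$
If moreover $\rho(x_0)\leq\eta^{1/2}$ and $\rho(x_j)\geq\eta^{1/4}$, then the left hand side equals $(1+O(\eta^{1/4}))\,v(x_j)$, and $F$ does not depend on $x_0$. Recall that $e^{bH}\leq1$ and $|F|\lesssim N^m$. It follows that the unnormalized integral of $F$ over our region, divided by $I$, equals
$$J(F)+O(C^N\eta^{b/4}).$$
The same holds with $1$ in place of $F$.

For $N$ particles in the potential $\varphi_1+\varphi_{a',\eta}$, the one-particle weight is $O(v)$, and it equals $(1+O(\eta))\,v$ on $\{\rho\geq\eta^{1/4}\}$. So the unnormalized integrals of $F$ and $1$ have the same expressions as above. Both expectations of $F$ are therefore $J(F)/J(1)+O(N^{-2})$. Using \eqref{well} twice, we get
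$$\E_{N+1}(F_{N+1})=\E_N^{\varphi_1}(F_{N+1})+O(N^{-2}).$$

\medskip
\noindent\textbf{Step 3: rescaling.} In the stereographic chart, $\bP_N^\varphi$ has Lebesgue density proportional to
$$\prod_{j<k}|z_j-z_k|^{2b}\prod_j(1+|z_j|^2)^{-s_N}e^{-\varphi(z_j)}.$$
Substitute $z\mapsto tz$, with $t^2=s_N/s_{N+1}$. We obtain $\E_N^{\varphi_1}(F_{N+1})=\E_N^{\varphi_2}(F_N)$, where
$$\varphi_2(z):=\varphi_1(tz)+s_N\log\frac{1+t^2|z|^2}{1+|z|^2}.$$
As $1-t^2=O(1/N)$, this function has bounded $\Cc^2$ norm on the sphere of diameter $1$. Near $o$, it equals $s_{N+1}\log(1+t^2|z|^2)-s_N\log(1+|z|^2)$, and its gradient is $O(|z|^3)$. On the rescaled sphere, we thus have everywhere
$$|\nabla\varphi_2(x)|\lesssim N^{-2}|x-o|^3.$$
Put $Y:=e^{-\nu(\varphi_2)}$. Then
$$\E^{\varphi_2}_N(F_N)-\E_N(F_N)=\Cov(F_N,Y)/\E(Y),$$
and $\E(Y)\geq1$ by Jensen's inequality. For $0\leq s\leq4$, the second derivative of $\log\E(Y^s)$ is $\Var^{s\varphi_2}(\nu(\varphi_2))$, which is $O(1)$ by \eqref{poincare}. The function and its first derivative vanish at $s=0$. Hence $\|Y\|_4\lesssim1$. Now \eqref{cov2} with $w=e^{\sqrt b\,|x-o|}$ and Lemma \ref{lem-moment} give
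$$\Cov(F_N,Y)^2\lesssim N^{-4}\,\|Y\|_4^2\,\Big\|\sum_j|x_j-o|^6e^{-2\sqrt b\,|x_j-o|}\Big\|_2\lesssim N^{-4}.$$
This proves \eqref{cauchy}.
\end{proof}

\begin{theorem}\label{thm-exp}
For every $0<\beta\leq2$, the sequence $N^{-1}\E(\Ec_N)-\frac12\log N$ converges.
\end{theorem}

\begin{proof}
Let $K$ and $u$ be Lipschitz functions with compact support in $[0,\infty)$, with $\int2tu(t)\,\dd t=1$. By rotation invariance,
$$\frac1N\,\E\Big(\sum_{j\neq k}K(|x_j-x_k|)\Big)=\E\Big(\sum_{j\neq k}u(|x_j-o|)K(|x_j-x_k|)\Big).$$
In the variables $\sqrt Nz_j$, the last test function converges uniformly to a Lipschitz function with compact support. So the expectation converges, by Proposition \ref{prop-limit} and Lemma \ref{lem-moment}. It follows that $\E(Q_\ell)/N$ converges for each fixed $\ell$. By \eqref{trunc}, so does $\E(U)/N$. Since $\E|Q_\ell|/N\lesssim\ell^{-2}$, the result follows from Lemma \ref{lem-decomp} and dominated convergence.
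\end{proof}

\begin{theorem}\label{thm-var}
We have $N\lesssim\Var(\Ec_N)\leq4N/\beta^2$.
\end{theorem}

\begin{proof}
For the upper bound, we use the sphere of diameter $1$. There $\Delta H=-4N(N-1)$ outside the diagonals. Let $\tau:\R\to[0,1]$ be smooth, nondecreasing and zero near $-\infty$. Integrating the divergence of $\tau(H)e^{bH}\nabla H$ gives $b\,\E(\tau(H)|\nabla H|^2)\leq4N(N-1)$. Let $\tau$ increase to $1$. Then apply \eqref{poincare} to $\max(H,-T)$ and let $T\to\infty$. We obtain
$$\Var(H)\leq\frac{N(N-1)}{b\,s_N}\leq\frac N{b^2}.$$

For the lower bound, we return to the rescaled sphere. Fix a smooth function $q$ on $\R$ with $q'(0)=1$ and $q(s)=0$ for $s\geq4$. For a scale $\ell$, put
$$F:=\sum_{j\neq k}q\big(|x_j-x_k|^2/\ell^2\big).$$
With $s=|x-y|^2/\ell^2$, a direct computation gives
$$K(x,y):=\ell^2\Delta_xq(s)=4sq''(s)+4q'(s)-\frac{\ell^2}N\big(4s^2q''(s)+8sq'(s)\big).$$
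We have $K(x,x)=4$ and $\int K(\cdot,y)\,\dd\m=0$. By Lemma \ref{lem-factor},
$$\frac{\ell^2}2\,\E(\Delta F)=\E\Big(\iint K\,\dd\nu\dd\nu\Big)-4N=-4N+O(N/\ell^2).$$
Fix $\ell$ large, independent of $N$. Then $|\E(\Delta F)|\gtrsim N$.

Let $V:=\Delta F+b\nabla H\cdot\nabla F$. After rescaling, Lemmas \ref{lem-generator} and \ref{lem-moment} give
$$\E(V^2)\lesssim\E\big(|\nabla^2F|^2+|\nabla F|^2\big)\lesssim N.$$
The functions $e^{bH}$ and $He^{bH}$ belong to $W^{1,1}(X^N)$, so we can integrate by parts. We get $\E(V)=0$ and
$$\E(HV)=-\E(\nabla H\cdot\nabla F)=b^{-1}\E(\Delta F).$$
Therefore $\Var(H)\geq\E(HV)^2/\E(V^2)\gtrsim N$.
\end{proof}

\section{Moments and Cumulants}\label{sec-cum}

This section contains the main estimate of the paper. As before, $S=S_N(h)$.

\begin{theorem}\label{thm-cum}
For every $r\geq2$, we have $|\kappa_r(\Ec_N)|\lesssim N$. For every $r\geq1$, we have
$$|\kappa(S,\Ec_N,\dots,\Ec_N)|\lesssim1\qquad\text{with $r$ copies of $\Ec_N$}.$$
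\end{theorem}

We first bound the joint cumulants of bumps with copies of $U$. The important point is the factor $\ell_i^{-1}$ gained for each bump.

\begin{lemma}\label{lem-vertex}
Let $p,q\geq0$ with $p+q\geq1$, and let $\psi_i$ be an $\ell_i$-bump at $a_i$ for $1\leq i\leq p$. For a small $c>0$ depending on $p+q$, put
$$\Lambda_i(x):=\ell_i^{-1}e^{-c|x-a_i|/\ell_i}.$$
Then, with $q$ copies of $U$, and for any local observable $F$ at a point $a$,
\begin{equation}\label{rooted}
\big|\kappa\big(F,\nu(\psi_1),\dots,\nu(\psi_p),U,\dots,U\big)\big|\lesssim\prod_i\Lambda_i(a).
\end{equation}
Moreover,
\begin{equation}\label{unrooted}
\big|\kappa\big(\nu(\psi_1),\dots,\nu(\psi_p),U,\dots,U\big)\big|\lesssim\varpi\int_X\prod_i\Lambda_i\,\dd\m,
\end{equation}
where $\varpi:=\min_i\ell_i$ if $q=0$ and $p\geq3$, and $\varpi:=1$ otherwise.
\end{lemma}

\begin{proof}
Since $\nu(1)=0$, we can write
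$$\nu(\psi_i)=\sum_{a'\in A_1}\nu\big(u_{a'}\cdot(\psi_i-\psi_i(a))\big).$$
The function $u_{a'}\cdot(\psi_i-\psi_i(a))$ is a $1$-bump at $a'$ multiplied by $O\big((1+|a-a'|)/\ell_i\big)$. It vanishes unless $|a-a_i|\leq5\ell_i$ or $|a'-a_i|\leq7\ell_i$. In both cases $|a-a_i|/\ell_i\leq7+|a-a'|$. So the multiplying factor is
$$\lesssim(1+|a-a'|)\,e^{c|a-a'|}\Lambda_i(a).$$
Expand also each $U$ as $\sum U_{a'}$, and apply Lemma \ref{lem-cluster}. If $c$ is small, the $p+q$ sums over $a'$ are bounded. This proves \eqref{rooted}.

We turn to \eqref{unrooted}. Each $\Lambda_i$ varies by a bounded factor on unit balls, so $\sum_{a\in A_1}\prod\Lambda_i(a)\lesssim\int\prod\Lambda_i\,\dd\m$. If $q\geq1$, expand one copy of $U$ as $\sum U_a$ and use \eqref{rooted}.

Let $q=0$, and assume that $\ell_1$ is the smallest scale. If $p=1$, the cumulant is zero. If $p\geq3$, write $\nu(\psi_1)=\sum_a\nu(u_a\psi_1)$. Each $u_a\psi_1$ is a $1$-bump at $a$ multiplied by $O(\ell_1\Lambda_1(a))$, and \eqref{rooted} gives the result.

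Finally, let $p=2$. Apply \eqref{cov2} to the real and imaginary parts, with the weight $w=\exp\big(\sqrt b\,\dist(\cdot,\B(a_1,5\ell_1))\big)$. We get
$$\big|\kappa(\nu(\psi_1),\nu(\psi_2))\big|^2\lesssim\ell_2^{-2}\int_{\B(a_2,5\ell_2)}w^{-2}\,\dd\m\lesssim\frac{\ell_1^2}{\ell_2^2}\,e^{-2c|a_1-a_2|/\ell_2}.$$
The square root of the last expression is $\lesssim\int_{\B(a_1,\ell_1)}\Lambda_1\Lambda_2\,\dd\m$.
\end{proof}

We now describe the graph expansion. By Lemma \ref{lem-decomp} and multilinearity, the cumulants in Theorem \ref{thm-cum} are sums of terms
\begin{equation}\label{term}
\kappa\big(Q_{\ell_1},\dots,Q_{\ell_k},U,\dots,U\big)\qquad\text{or}\qquad\kappa\big(S,Q_{\ell_1},\dots,Q_{\ell_k},U,\dots,U\big),
\end{equation}
with $r-k$ copies of $U$. Each $Q_{\ell_e}$ contains two factors $\nu$, which we call the \textit{legs} of the edge $e$.

Consider a partition of the set formed by the $2k$ legs, the copies of $U$, and $S$ if it is present. It defines a graph $\Gamma$, in which loops and multiple edges are allowed. The vertices are the blocks, and the edge $e$ joins the blocks containing its two legs. For a vertex $v$ with $p$ legs, let $\kappa_v$ be the finite signed measure on $X^p$ whose integral against $\psi_1\otimes\dots\otimes\psi_p$ is the joint cumulant of $\nu(\psi_1),\dots,\nu(\psi_p)$ and the other members of $v$. The \textit{value} of $\Gamma$ is
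$$I(\Gamma):=\int_{X^{2k}}\prod_e\Phi\big(|y_e-y_e'|/\ell_e\big)\prod_v\dd\kappa_v,$$
where $y_e,y_e'$ are the variables attached to the legs of $e$.

The formula of Leonov-Shiryaev \cite{lsh} states that a joint cumulant of products is a sum over the partitions of the factors which connect all the products. Each partition contributes the product of the cumulants of its blocks. By Lemma \ref{lem-factor}, it applies here and shows that \eqref{term} equals
$$\sum_{\Gamma\ \rm connected}I(\Gamma).$$
The number of terms is bounded in terms of $r$. Recall that a \textit{bridge} is an edge whose removal disconnects the graph.

\begin{lemma}\label{lem-bridge}
If $\Gamma$ has a bridge, then $I(\Gamma)=0$.
\end{lemma}

\begin{proof}
Remove the bridge $e$. One of the two components does not contain $S$. Integrate all the variables of this component, except the one attached to its leg of $e$. The result is a finite signed measure on $X$. It is invariant under rotations, because $\bP_N$, $U$ and all the kernels are invariant. So it is a multiple of $\omega$. Its total mass is zero, because $\nu(1)=0$. Hence it vanishes.
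\end{proof}

Call a vertex \textit{special} if it consists only of legs and has at least three of them. For such a vertex $v$, let $\ell_v$ be the smallest scale of its legs.

\begin{lemma}\label{lem-count}
Let $\Gamma$ be connected and without bridges, with at least one edge. Put $\ell_{\max}:=\max_e\ell_e$. There is a spanning tree $\mathcal T$ of $\Gamma$ such that
$$\prod_{v\ \rm special}\ell_v\ \prod_{e\notin\mathcal T}\ell_e^{-2}\leq\ell_{\max}^{-2}.$$
\end{lemma}

\begin{proof}
Build $\mathcal T$ by examining the edges in increasing order of scale, and keeping those which do not create a cycle. For $1\leq t<\ell_{\max}$, contract all the edges with $\ell_e\leq t$. We obtain a connected graph without bridges, with $V_t$ vertices and $E_t\geq1$ edges. The edges of $\mathcal T$ with $\ell_e>t$ form a spanning tree of it. Therefore
$$\#\{e\notin\mathcal T:\,\ell_e>t\}=E_t-V_t+1.$$
Every vertex of the contracted graph has degree at least $2$. Let $k_t$ be the number of special vertices with $\ell_v>t$. These vertices are not affected by the contraction, and they have degree at least $3$. Hence $2E_t\geq2V_t+k_t$, that is,
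$$2\,\#\{e\notin\mathcal T:\,\ell_e>t\}\geq k_t+2.$$
Integrating against $\dd t/t$ over $[1,\ell_{\max})$ gives
$$2\sum_{e\notin\mathcal T}\log\ell_e\geq\sum_{v\ \rm special}\log\ell_v+2\log\ell_{\max}.\qedhere$$
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm-cum}]
Consider first the terms without $S$. If $k=0$, then \eqref{unrooted} gives $|\kappa_r(U)|\lesssim N$. Let $k\geq1$. By Lemma \ref{lem-bridge}, we only need to bound $I(\Gamma)$ for a connected graph without bridges.

Apply Lemma \ref{lem-factor} to each edge $e$. Its kernel becomes a sum over $a_e\in A_{\ell_e}$ of integrals of products of two $\ell_e$-bumps at $a_e$. Then apply \eqref{unrooted} to each vertex $v$, with a common constant $c$. This introduces an integration variable $x_v\in X$. We sum over $a_e$ using
$$\sum_{a\in A_\ell}e^{-c|x-a|/\ell}e^{-c|y-a|/\ell}\lesssim e^{-c|x-y|/(2\ell)}.$$
Writing $v(e),v'(e)$ for the ends of $e$, we obtain
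$$|I(\Gamma)|\lesssim\prod_{v\ \rm special}\ell_v\int\prod_e\ell_e^{-2}\exp\Big(-\frac{c\,|x_{v(e)}-x_{v'(e)}|}{2\ell_e}\Big)\prod_v\dd\m(x_v).$$
Let $\mathcal T$ be given by Lemma \ref{lem-count}. For $e\notin\mathcal T$, bound the exponential by $1$. Then integrate the variables one by one, starting from the leaves of $\mathcal T$. Each edge of $\mathcal T$ contributes $O(1)$, and the last vertex contributes $\m(X)=N$. Therefore
$$|I(\Gamma)|\lesssim N\prod_{v\ \rm special}\ell_v\prod_{e\notin\mathcal T}\ell_e^{-2}\leq N\ell_{\max}^{-2}.$$
There are at most $(i+1)^k$ choices of scales with $\ell_{\max}=2^i$. Since $\sum_i(i+1)^k4^{-i}<\infty$, the first assertion follows.

If $S$ is present, we use \eqref{rooted} for the vertex containing $S$. Its variable is then fixed at $o$, and we take it as the last vertex. The same computation gives the bound without the factor $N$.
\end{proof}

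\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Differentiating $\log Z_N(\beta)$, we have
\begin{equation}\label{deriv}
2f_N'=\frac{\E(\Ec_N)}N-\frac12\log N,\qquad2^rf_N^{(r)}=\frac{\kappa_r(\Ec_N)}N\quad\text{for }\,r\geq2.
\end{equation}
By Theorem \ref{thm-exp}, $f_N'$ converges pointwise on $(0,2]$. By Theorem \ref{thm-cum}, each higher derivative is bounded on compact subsets, uniformly in $N$. The Arzel\`a-Ascoli theorem shows that $f_N'$ converges, with all its derivatives, uniformly on compact subsets.

At $\beta=2$, the monomials $z^j$ are orthogonal sections of $\mathcal O(N-1)$, with squared norms $j!(N-1-j)!/N!$. Hence
$$Z_N(2)=e^{N(N-1)/2}\,(N!)^{1-N}\prod_{j=0}^{N-1}(j!)^2,$$
and Stirling's formula gives $f_N(2)\to\frac12\log(2\pi)-\frac32$. So $f_N$ converges to a smooth function $f$ in the stated sense. The asymptotics of the expectation and of the cumulants follow from \eqref{deriv}. Theorem \ref{thm-var} gives $0<\beta^2f''\leq1$.

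Let $Y_N:=(\Ec_N-\E(\Ec_N))/\sqrt{\Var(\Ec_N)}$. It has mean $0$ and variance $1$. By Theorems \ref{thm-var} and \ref{thm-cum}, we have $|\kappa_r(Y_N)|\lesssim N^{1-r/2}$ for $r\geq3$. Thus all the moments of $Y_N$ converge to those of $\mathcal N(0,1)$, which implies convergence in law.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-local}]
The statistic $S=S_N(h)$ does not depend on $\beta$. So the $r$-th derivative of $\E(S)$ is $2^{-r}\kappa(S,\Ec_N,\dots,\Ec_N)$. By Theorem \ref{thm-cum}, it is bounded on compact subsets of $(0,2]$, uniformly in $N$. We conclude by Proposition \ref{prop-limit} and the Arzel\`a-Ascoli theorem.
\end{proof}

\section{Remark on the energy on complex manifolds}\label{sec-remk}

Let $X$ now be a compact complex manifold of any dimension, with a positive Hermitian line bundle $\mathcal L$. Use the K\"ahler metric given by its curvature. Let $\det S_n$ be the Slater determinant of a basis of $H^0(X,\mathcal L^n)$, and let $N$ be the dimension of this space. The natural energy is $H:=\log|\det S_n|^2$. The corresponding $\beta$-ensemble has density proportional to $e^{\beta H/2}$ on $X^N$. The upper bound in Theorem \ref{thm-var} extends to this setting.

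\begin{proposition}
For $0<\beta\leq2$, as $n\to\infty$,
$$\Var(H)\leq\Big(\frac{4\dim X}{\beta^2}+O(n^{-1})\Big)N.$$
\end{proposition}

\begin{proof}
Normalize the norms of forms so that the curvature of $\mathcal L$ is the identity. Multiply the metric of $(\mathcal L^n)^{\boxtimes N}$ by $e^{-(1-b)\chi_T(H)}$. The operator $R$ in \eqref{bochner} is then at least $bn-C$. Every antisymmetric holomorphic section is a multiple of $\det S_n$. So the proof of \eqref{poincare} gives $\Var(F)\leq\E(|\dbar F|^2)/(bn-C)$ for real symmetric Lipschitz $F$. Outside the divisor of $\det S_n$, the complex Hessian of $H$ is $-n$ times the identity. As in the proof of Theorem \ref{thm-var}, we get $b\,\E(|\dbar H|^2)\leq nN\dim X$. Apply the variance bound to $\max(H,-T)$ and let $T\to\infty$.
\end{proof}

The weighted estimate \eqref{cov} does not extend in the same way. Its proof uses that the determinant vanishes only where two particles meet, and this fails when $\dim X\geq2$. We do not know whether $H$ satisfies a central limit theorem in that case, even for $\beta=2$.

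\end{document}
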